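\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rem}[Prop]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}} \def\A{{\mathbb A}} \def\F{{\mathbb F}}
\def\e{\varepsilon}
\def\bG{\mathbf{G}} \def\bT{\mathbf{T}} \def\bX{\mathbf{X}}
\def\bH{\mathbf{H}} \def\bZ{\mathbf{Z}}
\def\cA{{\mathcal A}} \def\cC{{\mathcal C}} \def\cF{{\mathcal F}}
\def\cG{{\mathcal G}} \def\cL{{\mathcal L}} \def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\fg{{\mathfrak g}} \def\ff{{\mathfrak f}} \def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}} \def\fS{{\mathfrak S}} \def\fA{{\mathfrak A}}
\def\sA{{\mathsf A}} \def\sB{{\mathsf B}} \def\sC{{\mathsf C}}
\def\sD{{\mathsf D}} \def\sE{{\mathsf E}}
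\def\Gal{\operatorname{Gal}} \def\disc{\operatorname{disc}}
\def\rd{\operatorname{rd}} \def\Cl{\operatorname{Cl}}
\def\rec{\operatorname{rec}} \def\Nm{\operatorname{Nm}}
\def\ad{\operatorname{ad}} \def\Lie{\operatorname{Lie}}
\def\PGL{\operatorname{PGL}}

\begin{document}

\title[The optimal exponent for Galois orbits]{The optimal exponent for
Galois orbits of special points on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Shimura variety attached to an adjoint group $\bG$, and let
$w$ be the order of the Weyl group of $\bG$ multiplied by the order of
the Galois group of its Dynkin diagram. We prove unconditionally that the
degree of a special point $p\in S$ is $\gg\disc(p)^{1/w-\e}$, and that
the exponent $1/w$ is optimal for every $S$. Even when $S$ is not of
abelian type, the proof works with abelian varieties. It uses neither
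point counting, nor $p$-adic Hodge theory, nor any bound for heights on
$S$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(\bG,\bX)$ be a Shimura datum in the sense of \cite{Milne}, with
$\bG$ non-trivial and of adjoint type. Fix a compact open subgroup
$K\subset\bG(\A_f)$ and a connected component $X$ of $\bX$. Put
$\Gamma=K\cap\bG(\Q)^+$ and let $\pi\colon X\to S=\Gamma\backslash X$ be
the quotient map. We call $S$ a Shimura variety, and we fix a number field
$F$ over which it has a canonical model.

For a number field $k$ we write $d_k$ for the absolute value of its
discriminant and $\rd(k)=d_k^{1/[k:\Q]}$ for its root discriminant. Let
$p=\pi(x)$ be a special point, $\bT$ the Mumford-Tate torus of $x$, and
$L$ the splitting field of $\bT$. The group $K_\bT=K\cap\bT(\A_f)$ has
finite index in the maximal compact subgroup $K_\bT^m$ of $\bT(\A_f)$.

\begin{Def}[\cite{BSY}]
Put $I(p)=[K^m_\bT:K_\bT]$. The \emph{discriminant} of $p$ is
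$\disc(p)=I(p)\,d_L$.
\end{Def}

The arithmetic input in the proof of the Andr\'e-Oort conjecture is an
estimate
\begin{equation}\label{eq:LGO}
  [F(p):F]\gg\disc(p)^{\delta}\qquad\text{for some }\delta=\delta(S)>0.
\end{equation}
Bounds of this kind were obtained by Tsimerman \cite{Ts1} and by Ullmo and
Yafaev \cite{UY1}, under the Generalised Riemann Hypothesis in general
and unconditionally in small dimension or for sufficiently generic points.
Tsimerman \cite{Ts2} then proved \eqref{eq:LGO} for $\cA_g$, using the
averaged Colmez formula \cite{AGHM,YZ} and isogeny estimates. For
arbitrary $S$, Binyamini, Schmidt and Yafaev \cite[Theorem~1]{BSY} deduced
\eqref{eq:LGO} from a conjectural bound for the heights of special points.
That bound is a theorem of Pila, Shankar and Tsimerman \cite{PST}, proved
with $p$-adic Hodge theory. Guo and Zhao \cite{GZ} have recently given
another proof, in which they report and address several gaps in
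\cite{PST}. The resulting exponent $\delta(S)$ comes from the counting
theorem of \cite{Bin} and is not explicit.

In this paper we determine the best exponent for every $S$. Let $W$ be the
Weyl group of $\bG_{\overline\Q}$, let $F_0$ be the Galois extension of
$\Q$ cut out by the Galois action on the Dynkin diagram of $\bG$, and put
\[
  w=\#W\cdot[F_0:\Q].
\]

\begin{Thm}\label{thm:main}
For every $\e>0$ there is $C>0$, depending only on $S$, $F$ and $\e$, such
that every special point $p$ of $S$ satisfies
\[
  [F(p):F]\ \ge\ C\,I(p)^{1-\e}\,d_L^{\,1/w-\e}\ \ge\ C\disc(p)^{1/w-\e}.
\]
\end{Thm}

\begin{Thm}\label{thm:sharp}
Every $S$ contains a sequence of special points along which
$d_L\to\infty$, $I(p)=d_L^{o(1)}$ and
\[
  [F(p):F]=\disc(p)^{1/w+o(1)}.
\]
\end{Thm}

Thus \eqref{eq:LGO} holds for all $\delta<1/w$ and fails for all
$\delta>1/w$. For a modular curve $w=2$, and we recover the exponent in
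Siegel's theorem. For $\mathrm{PGSp}_{2g}$ we have $w=2^gg!$, and for an
absolutely simple group of type $\sE_7$ we have $w=2903040$.

Our main tool is a statement about tori. Let $E\subset\C$ be a Galois CM
field, $\bT$ a torus over $\Q$ split by $E$, and $\mu\in X_*(\bT)$. The
reciprocity map
\[
  \rec\colon\A_{E,f}^\times\to\bT(\A_f),\qquad s\mapsto\Nm_{E/\Q}(\mu(s)),
\]
induces a map to the class group
$\Cl(\bT)=\bT(\Q)\backslash\bT(\A_f)/K^m_\bT$. Let $f_E(\bT,\mu)$ be the
order of its image.

\begin{Thm}\label{thm:period}
Suppose that $\bT(\R)$ is compact and that the conjugates of $\mu$ span
$X_*(\bT)\otimes\Q$. Let $H\subset\Gal(E/\Q)$ be a subgroup not containing
complex conjugation, and let $\omega\in X^*(\bT)\otimes\Q$ satisfy
\[
  h\omega-\omega\in X^*(\bT),\qquad
  |\langle h\omega-\omega,\sigma\mu\rangle|\le1
  \qquad(h\in H,\ \sigma\in\Gal(E/\Q)).
\]
Let $H_\omega$ be the stabiliser of $\omega$ in $H$. Then for every $\e>0$
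\[
  f_E(\bT,\mu)\gg_{[E:\Q],\e}
  d_E^{-\e}\,\frac{\rd(E^{H_\omega})}{\rd(E^H)}.
\]
\end{Thm}

To prove this we complete $\omega$ to a CM type, in the spirit of a
construction of Deligne \cite{Del} which is also used in \cite{PST}. The
field of moduli of the resulting abelian variety may have degree much
larger than $f_E(\bT,\mu)$. However, Hilbert's Theorem~90 shows that a
proportion roughly $1/f_E(\bT,\mu)$ of its conjugates have a period
lattice coming from a subfield, and hence a very short period. This is
enough, because the version of the Masser-W\"ustholz period theorem due to
Gaudron and R\'emond \cite{GR} bounds an average over all conjugates.

Every subsystem of type $\sA$ in the root system of $\bG$ provides a pair
$(H,\omega)$, whether or not $S$ is of abelian type. In this way
\eqref{eq:LGO} follows for all $S$ without using \cite{BSY,PST,GZ}; see
Remark~\ref{rem:explicit}. To reach the optimal exponent we also use the
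Brauer-Siegel method of \cite{Ts1,UY1}. We show that whenever that method
fails, the Galois group of $L$ is so small that Theorem~\ref{thm:period}
gives the required bound. We do not address the effectivity of $C$, and we
do not determine the order of magnitude of every individual orbit (see
Remark~\ref{rem:torsion}).

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section we reduce Theorem~\ref{thm:main} to
Proposition~\ref{prop:roots} below. That proposition is deduced from
Theorem~\ref{thm:period} in Section~\ref{sec:roots}.

\subsection{Notation}

The field $F_0$ lies in the splitting field of a maximal torus which is
compact over $\R$, so it is totally real or CM. In order to pass to factors
of $\bG$, in this section and in Section~\ref{sec:roots} we allow $F_0$ to
be replaced by any fixed larger Galois field which is totally real or CM.
Implied constants may depend on $S$, $F$ and $F_0$. We write $a\lesssim b$
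if $a\ll_\e d_L^\e\,b$ for every $\e>0$. A product of bounded factors, one
for each prime dividing $d_L$, is $\lesssim1$.

Let $\mu\in Y=X_*(\bT)$ be the Hodge cocharacter of $x$. As $\bG$ is
adjoint, $\bT(\R)$ is compact and $L$ is a Galois CM field. Put
\[
  E=LF_0,\qquad \cG=\Gal(E/\Q),\qquad \cG^0=\Gal(E/F_0),\qquad
  f=f_E(\bT,\mu).
\]
Replacing $E$ by an extension of bounded degree changes $f$ by a bounded
factor. Let $\Lambda\subset Y$ be the lattice spanned by the orbit
$\cG\mu$. Since $\bT$ is the Mumford-Tate group, $M=Y/\Lambda$ is finite.

Choose a maximal $\Q$-torus of $\bG$ containing $\bT$, with root system $R$
and Weyl group $W$. Its character lattice is the root lattice $Q$, and its
cocharacter lattice is the coweight lattice $P^\vee$. We write $Q^\vee$ for
the coroot lattice. By the axioms of a Shimura datum, each element of
$\cG\mu$ pairs with each root to $0$ or $\pm1$, and $\cG\mu$ has non-zero
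projection to every irreducible component of $R$. Since $Y$ is the
saturation of $\Lambda$ in $P^\vee$, there are only finitely many
possibilities for $(\Lambda,Y)$. In particular $\#M\ll1$.

Let $R_\bT$ be the set of roots trivial on $\bT$, and choose a positive
system $R_\bT^+$ in it. We modify the Galois action on $R$ by composing
each automorphism with the unique element of $W(R_\bT)$ which makes it
preserve $R^+_\bT$. This is again an action, and it is the one we use from
now on. The actions on $Y$ and on the Dynkin diagram are unchanged. The
pointwise stabiliser of $Y$ in $W$ is $W(R_\bT)$, so the new action factors
through $\cG$ and identifies $\cG^0$ with a subgroup of $W$. We put
\[
  m=[W:\cG^0].
\]
For $\tau\in\cG$ and $\omega\in Q\otimes\Q$ we have:
\begin{equation}\label{eq:nontriv}
  \text{if $\tau\omega-\omega$ is a root, then it is non-trivial on $\bT$.}
\end{equation}
Otherwise its translates by the powers of $\tau$ would all lie in
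$R_\bT^+$, or all in $-R_\bT^+$, whereas their sum is zero.

\subsection{The level}

The next statement is essentially contained in \cite{EY,UY2}. We include
the proof.

\begin{Prop}\label{prop:level}
For every $\e>0$ we have
$I(p)^{1-\e}f\lesssim[F(p):F]\ll I(p)\,\#\Cl(\bT)$.
\end{Prop}

\begin{proof}
Shrinking $K$ changes all terms by bounded factors. So we may assume that
$K$ is neat and is the principal congruence subgroup of some level $N$ for
a lattice $\fg_\Z$ in $\fg=\Lie\bG$.

The conjugates of $p=[x,1]$ over $E$ are the points $[x,\rec(s)]$. The map
$t\mapsto[x,t]$ is injective on $\bT(\Q)\backslash\bT(\A_f)/K_\bT$. Indeed,
if $[x,t]=[x,t']$, then $\gamma tt'^{-1}\in K$ for a rational point
$\gamma$ of the centraliser $\bZ$ of $\bT$. As $\bZ(\R)$ is compact, the
image of $\gamma$ in $\bZ/\bT$ has finite order, and it is trivial by
neatness. The upper bound follows.

Put $n=\#M\cdot\#\cG$. The group $\rec(\widehat\cO_E^\times)$ is the image
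of $\Lambda\otimes\widehat\cO_E^\times$ under the norm, so it contains the
$n$-th powers in $K^m_\bT=(Y\otimes\widehat\cO_E^\times)^{\cG}$. The group
$\bT(\Q)\cap K_\bT^m$ has bounded order. Writing
$B_q=K^m_{\bT,q}/K_{\bT,q}$ additively, we obtain
\[
  [F(p):F]\gg f\prod_{q\text{ prime}}\#(nB_q).
\]
Each $B_q$ has a bounded number of generators, so $\#(nB_q)\gg\#B_q$. It
therefore suffices to show that $\#B_q\gg q$ whenever $q\nmid Nd_L$ and
$B_q\ne0$.

For such $q$ put $j=\#B_q$. The $\Z_q$-algebra generated by the $j$-th
powers in $K^m_{\bT,q}=\bT(\Z_q)$ preserves $\fg_\Z\otimes\Z_q$. Suppose
that the characters $j\alpha$, where $\alpha$ runs over the distinct weights
of $\bT$ on $\fg$, were distinct on $\bT(\F_q)$. By independence of
characters and Nakayama's lemma, our algebra would be the maximal order of
the algebra spanned by $\bT(\Q_q)$. It would then contain $\bT(\Z_q)$, and
$B_q$ would vanish. Hence $j(\alpha-\beta)$ is trivial on $\bT(\F_q)$ for
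two weights $\alpha\neq\beta$. This means that it lies in
$(q\theta-1)X^*(\bT)$, where $\theta$ is the isometry given by Frobenius.
The non-zero vectors of this lattice have length $\gg q$, so $j\gg q$.
\end{proof}

\subsection{Class groups}

Let $Y'$ be a $\cG$-lattice of bounded rank, $\bT'$ the torus with
cocharacter lattice $Y'$, and $\ff(Y')$ the Artin conductor. The
Brauer-Siegel theorem for tori \cite[Theorem~1.3]{Ts1} (see also
\cite{UY1}) gives
\begin{equation}\label{eq:BS}
  \ff(Y')^{1/2}\lesssim\#\Cl(\bT')\lesssim\ff(Y')^{1/2}
  \qquad\text{if $\bT'(\R)$ is compact.}
\end{equation}
For any $\cG$-module $V$, let $\cC(V)=(V\otimes\Cl(E))_\cG$ be the group
of coinvariants. The functor $\cC$ is right exact. The next two statements
are variants of results in \cite[\S5]{Ts1}.

\begin{Lem}\label{lem:coinv}
The kernel and the cokernel of the norm map $\cC(Y')\to\Cl(\bT')$ have order
$\lesssim1$.
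\end{Lem}

\begin{proof}
Let $C_E$ be the id\`ele class group and
$U_E=\widehat\cO_E^\times\times(E\otimes\R)^\times$. The norm maps form a
commutative diagram with exact rows
\[
\begin{CD}
Y'\otimes U_E @>>> (Y'\otimes C_E)_\cG @>>> \cC(Y') @>>> 0\\
@VVV @VVV @VVV\\
(Y'\otimes U_E)^\cG @>>> \bT'(\A)/\bT'(\Q) @>>> \Cl(\bT') @>>> 0.
\end{CD}
\]
Since $\bT'(\A)/\bT'(\Q)$ embeds in $(Y'\otimes C_E)^\cG$, the kernel and
cokernel of the middle map embed in $\widehat H^i(\cG,Y'\otimes C_E)$ for
$i=-1,0$. By the Tate-Nakayama theorem these groups are isomorphic to
$\widehat H^{i-2}(\cG,Y')$, so they have bounded order. The cokernel of the
left map is a product of local groups of bounded order, which vanish at the
unramified finite places. The snake lemma concludes the proof.
\end{proof}

Call a finite $\cG^0$-module \emph{unipotent} if $\cG^0$ acts trivially on
its composition factors. This holds if it has a filtration with steps of
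order at most $2$, or if both the module and $\cG^0$ are $2$-groups.

\begin{Prop}\label{prop:class}
\begin{enumerate}
\item We have $f\gtrsim\ff(Y)^{1/2}/\#\cC(M)$.
\item Let $\Lambda_1\subset\Lambda$ be a $\cG$-submodule with saturation
$Y_1$ in $P^\vee$. If $Y_1/\Lambda_1$ is unipotent, then
$f\gtrsim\ff(Y_1)^{1/2}$.
\end{enumerate}
\end{Prop}

\begin{proof}
The image of $\rec$ in $\Cl(\bT)$ is the image of $\cC(\Lambda)$, and the
cokernel of $\cC(\Lambda)\to\cC(Y)$ is $\cC(M)$. So (1) follows from
Lemma~\ref{lem:coinv} and \eqref{eq:BS}.

For (2), the image $M_1$ of $Y_1$ in $M$ is unipotent of bounded order.
Hence $\#\cC(M_1)$ is at most a bounded power of the order of
$\Cl(E)_{\cG^0}=\cC(\Z[\cG/\cG^0])$. By Lemma~\ref{lem:coinv} this order is
$\lesssim\#\Cl(F_0)\ll1$. Since $M/M_1$ is a quotient of $Y/Y_1$, we get
\[
  \#\cC(M)\lesssim\#\cC(Y/Y_1)\lesssim\ff(Y)^{1/2}\,\ff(Y_1)^{-1/2},
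\]
and (1) applies.
\end{proof}

\begin{Rem}\label{rem:torsion}
One expects that $f\gtrsim\#\Cl(\bT)$ for every special point. We do not
prove this, and it includes open cases of the conjecture on torsion in class
groups. For example, take the Hilbert modular variety of a cyclic quintic
field $F_0$, the torus given by $F_0(\sqrt{-D})$, and $\mu=(1,1,1,1,-1)$.
The sum of the coordinates maps $M$ onto $\Z/3\Z$, and
Lemma~\ref{lem:coinv} gives
$\#\Cl(\bT)/f\gtrsim\#\Cl(\Q(\sqrt{-D}))[3]$.
\end{Rem}

\subsection{Reduction to simple groups}

\begin{Prop}\label{prop:roots}
\begin{enumerate}
\item If $m=1$, then $\rd(L)\lesssim f$.
\item If $\bG$ is $\Q$-simple and $m\ge2$, then $\rd(L)\lesssim f^{m-1}$.
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F_0$ as in the introduction. Let $\bG_1,\dots,\bG_n$ be the
$\Q$-simple factors of $\bG$, with Weyl groups $W_j$. Let $L_j$ be the
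splitting field of the image of $\bT$ in $\bG_j$, so that $L=L_1\cdots L_n$.
We apply Proposition~\ref{prop:roots} to projections of $x$, always with the
same field $F_0$. The number $f$ attached to a projection is $\ll f$, by
functoriality of $\rec$. Put
\[
  m_j=\frac{\#W_j}{[L_1\cdots L_jF_0:L_1\cdots L_{j-1}F_0]}.
\]
Then $m=\prod m_j$, and $m_j$ is a multiple of the index
$\#W_j/[L_jF_0:F_0]$ attached to the $j$-th projection. Hence
$\rd(L_j)\lesssim f^{m_j-1}$ whenever $m_j\ge2$. The projection to the
product of the factors with $m_j=1$ has index $1$, so the compositum of the
corresponding fields $L_j$ has root discriminant $\lesssim f$.

The root discriminant of a compositum is at most the product of the root
discriminants, and $1+\sum(m_j-1)\le\prod m_j$. Therefore
$\rd(L)\lesssim f^m$. As $[L:\Q]\le[E:\Q]=w/m$, we obtain
\[
  d_L^{1/w}\le\rd(L)^{1/m}\lesssim f.
\]
The theorem now follows from Proposition~\ref{prop:level}.
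\end{proof}

\section{Periods of abelian varieties: proof of Theorem~\ref{thm:period}}

We use two known results, in which $h_F$ denotes the stable Faltings height.
First, let $(A,\cL)$ be a geometrically simple polarised abelian variety of
dimension $g$ over a number field $k'$. For $\iota\colon k'\to\C$, let
$\rho_\iota$ be the length of the shortest non-zero period of $A_\iota$ for
the Riemann form of $\cL_\iota$. Then \cite[Th\'eor\`eme~1.2]{GR} states that
\begin{equation}\label{eq:GR}
  \frac1{[k':\Q]}\sum_\iota\frac{(\deg_\cL A)^{1/g}}{\rho_\iota^2}
  \le50g^{2g+6}\max(1,h_F(A),\log\deg_\cL A).
\end{equation}
Second, suppose that $A$ is simple and has complex multiplication by the ring
of integers of a CM field $k$ of degree $2g$. Then \cite[\S3]{Ts2} gives
\begin{equation}\label{eq:height}
  h_F(A)\le C(g,\e)\,d_k^\e.
\end{equation}

In this section $\cG=\Gal(E/\Q)$, $c\in\cG$ is complex conjugation and
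$f=f_E(\bT,\mu)$. Implied constants depend only on $[E:\Q]$ and $\e$.

\subsection{The CM type}

Let $\cG$ act on functions on $\cG$ by $(\tau u)(\sigma)=u(\tau^{-1}\sigma)$.
Sending $\chi\in X^*(\bT)\otimes\Q$ to the function
$\sigma\mapsto\langle\chi,\sigma\mu\rangle$ is equivariant and injective, and
we identify $\chi$ with this function. Since $\bT(\R)$ is compact,
$\omega(c\sigma)=-\omega(\sigma)$.

By hypothesis, on each coset $H\sigma$ the function $\omega$ takes either a
single value or two values differing by $1$. On cosets of the second kind, let
$\psi$ be $1$ where $\omega$ takes the larger value and $0$ elsewhere. The
central element $c\notin H$ groups the cosets of the first kind in pairs. Let
$\psi$ be $1$ on one coset of each pair and $0$ on the other. We obtain
$\psi\colon\cG\to\{0,1\}$ with
\[
  \psi+c\psi=1,\qquad h\psi-\psi=h\omega-\omega\in X^*(\bT)\quad(h\in H).
\]

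Let $J$ be the stabiliser of $\psi$ in $\cG$, and let $J_0\supset J$ be the
stabiliser of its class modulo $X^*(\bT)$. Put $k=E^J$ and $k_0=E^{J_0}$. We
have $H\subset J_0$ and $H\cap J=H_\omega$, so $k_0\subset E^H$ and
$E^{H_\omega}=kE^H$. The different of $kE^H/E^H$ divides that of $k/k_0$,
whence
\begin{equation}\label{eq:different}
  \frac{\rd(E^{H_\omega})}{\rd(E^H)}\le\frac{\rd(k)}{\rd(k_0)}.
\end{equation}

The field $k$ is a CM field, say of degree $2g$, and
$\Phi=\{\sigma^{-1}|_k:\psi(\sigma)=1\}$ is a CM type. It is primitive by the
definition of $J$. Its reflex norm, composed with the norm from $E$ to the
reflex field, is
\[
  \A^\times_{E,f}\to\A^\times_{k,f},\qquad
  s\mapsto s^\psi=\prod_{\sigma\in\cG}\sigma(s)^{\psi(\sigma)}.
\]
In the same notation, $\chi(\rec(s))=s^\chi$ for $\chi\in X^*(\bT)$.

\subsection{The ideal classes}

Call $y\in k^\times$ \emph{balanced} if $|\iota(y)|$, for
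$\iota\colon k\to\C$, depends only on $\iota|_{k_0}$. Let
$\cU\subset\A_{E,f}^\times$ be the group of those $s$ for which
\begin{equation}\label{eq:U}
  s^\psi\cO_k=y\,\fb\,\cO_k
\end{equation}
with $y$ balanced and $\fb$ a fractional ideal of $k_0$. It contains
$\widehat\cO_E^\times$. It also contains $E^\times$, because
$s^\psi\overline{s^\psi}\in\Q$ for $s\in E^\times$.

\begin{Lem}\label{lem:90}
We have $[\A_{E,f}^\times:\cU]\ll d_E^\e f$.
\end{Lem}

\begin{proof}
The id\`eles $s$ with $\rec(s)\in\bT(\Q)K^m_\bT$ form a subgroup of index $f$.
Let $s$ be one of them, say $\rec(s)\in tK^m_\bT$ with $t\in\bT(\Q)$. The
characters $\chi_j=j\psi-\psi$, for $j\in J_0$, form a cocycle. Hence so do
the numbers $\chi_j(t)\in E^\times$. By Hilbert's Theorem~90 there is
$y\in E^\times$ with $\chi_j(t)=j(y)/y$ for all $j\in J_0$.

We have $y\in k$, since $\chi_j=0$ for $j\in J$. Every conjugate of
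$\chi_j(t)$ has absolute value $1$, because $\bT(\R)$ is compact, so $y$ is
balanced. Finally
\[
  j(s^\psi)/s^\psi=\chi_j(\rec(s))\in\chi_j(t)\,\widehat\cO_E^\times.
\]
Thus the ideal $y^{-1}s^\psi\cO_k$ becomes $J_0$-invariant when extended to
$E$. Among the $J_0$-invariant fractional ideals of $E$, those extended from
$k_0$ form a subgroup whose index is the product of the ramification indices
in $E$ of the primes of $k_0$. This product is $\ll d_E^\e$, and the lemma
follows.
\end{proof}

\subsection{The periods}

The successive minima of $\cO_k$ are $\gg1$ and their product is
$\ll d_k^{1/2}$, so its covering radius is $\ll d_k^{1/2}$. Hence there are
$Z\asymp d_k^{1/2}$ and $z\in\cO_k$ with $|\varphi(z)-3iZ/4|\le Z/4$ for all
$\varphi\in\Phi$. The element $\zeta=z-\bar z$ satisfies
$Z\le\operatorname{Im}\varphi(\zeta)\le2Z$. It defines a polarisation $\cL$ on
the simple abelian variety $A=\C^\Phi/\Phi(\cO_k)$, with Riemann form
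\[
  \|u\|^2=2\sum_{\varphi\in\Phi}|\varphi(\zeta)|\,|u_\varphi|^2.
\]
The degree $\deg_\cL A$ is $g!$ times the covolume of the period lattice, so
\[
  (\deg_\cL A)^{1/g}\asymp Z\rd(k).
\]

Let $k'\subset\C$ be a number field of definition of $(A,\cL)$ containing the
Hilbert class field of $E$. Consider the embeddings $\iota\colon k'\to\C$
which fix $E$ and act on the Hilbert class field by the Artin symbol of an
element of $\cU$. By Lemma~\ref{lem:90}, they form a proportion
$\gg d_E^{-\e}/f$ of all embeddings. For such $\iota$, the main theorem of
complex multiplication \cite[Theorem~18.6]{Sh} identifies $A_\iota$ with
$\C^\Phi/\Phi(\fc)$, where $\fc=y\fb\cO_k$ is as in \eqref{eq:U}. The Riemann
form becomes $\Nm(\fc)^{-1/g}\|u\|^2$.

Since $y$ is balanced, Minkowski's theorem for the lattice $\fb\subset k_0$
gives a non-zero $\beta\in\fb$ with
\[
  |\varphi(y\beta)|\le\rd(k_0)^{1/2}\Nm(\fc)^{1/2g}\qquad(\varphi\in\Phi).
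\]
Hence $\rho_\iota^2\ll Z\rd(k_0)$. We keep only these embeddings in
\eqref{eq:GR} and use \eqref{eq:height}. This gives
\[
  \frac{d_E^{-\e}}f\cdot\frac{\rd(k)}{\rd(k_0)}\ll d_E^\e.
\]
Together with \eqref{eq:different}, this proves Theorem~\ref{thm:period}.
\qed

\section{Ramification and root systems: proof of
Proposition~\ref{prop:roots}}\label{sec:roots}

We return to the notation of Section~\ref{sec:main}.

\subsection{Costs}

Consider the primes $q$ which ramify in $E$ and do not divide
$d_{F_0}\cdot\#W$. They are odd, and their inertia groups are tame and lie in
$\cG^0$. For each of them choose a generator $\sigma_q$ of an inertia group,
and let $e_q$ be its order. We say that a subset $\cA\subset\cG^0$
\emph{costs} $\kappa$ if
\[
  \prod_{\sigma_q\in\cA}q^{1-1/e_q}\lesssim f^\kappa.
\]
Costs add under unions. The omitted primes contribute a bounded factor to
$\rd(E)$. So if $\cG^0$ costs $\kappa$, then
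$\rd(L)\le\rd(E)\lesssim f^\kappa$.

\begin{Lem}\label{lem:alg}
Let $\Lambda_1$ be as in Proposition~\ref{prop:class}(2). The set of elements
of $\cG^0$ acting non-trivially on $\Lambda_1$ costs $2$. If $\cG^0$ acts
faithfully on $\Lambda_1$, then $\cG^0$ costs $1$. In particular, $\cG^0$
costs $1$ if $M$ is unipotent.
\end{Lem}

\begin{proof}
The exponent of $q$ in $\ff(Y_1)$ is the rank of $\sigma_q-1$ on $\Lambda_1$.
It is at least $1$ if $\sigma_q$ acts non-trivially, and at least $2$ if
$\sigma_q$ acts with order greater than $2$.
\end{proof}

This already proves Proposition~\ref{prop:roots}(1). Indeed, if $\cG^0=W$,
then $\cG\mu$ spans $P^\vee\otimes\Q$. So every root $\alpha$ pairs to $\pm1$
with some $\lambda\in\cG\mu$, and
$\pm\alpha^\vee=\lambda-s_\alpha\lambda\in\Lambda$. Thus
$\Lambda\supset Q^\vee$, and $M$ is unipotent because $W$ acts trivially on
$P^\vee/Q^\vee$.

Next we put Theorem~\ref{thm:period} in a convenient form. Call a non-empty
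finite set $\Omega\subset Q\otimes\Q$ \emph{thin} if the differences of its
elements lie in $Q$ and pair with every element of $\cG\mu$ to $0$ or $\pm1$.
A set whose non-zero differences are roots is thin.

Let $\cF$ be a non-empty finite $\cG$-stable family of thin sets. Choose
$\Omega\in\cF$ uniformly at random, and then $\omega\in\Omega$ uniformly at
random. For $\tau,\sigma\in\cG^0$ put
\begin{align*}
  \delta(\tau)&=\operatorname{Prob}\bigl(\tau\Omega=\Omega\text{ and }
  \tau\omega-\omega\text{ is non-trivial on }\bT\bigr),\\
  \bar\delta(\sigma)&=\text{the mean of $\delta$ on the group }
  \langle\sigma\rangle.
\end{align*}

\begin{Lem}\label{lem:thin}
We have $\prod_qq^{\bar\delta(\sigma_q)}\lesssim f$. In particular, $\cA$
costs $\kappa$ if $\bar\delta(\sigma)\ge1/\kappa$ for all $\sigma\in\cA$, or
if $\delta(\tau)\ge1/\kappa$ for all non-trivial powers $\tau$ of elements of
$\cA$.
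\end{Lem}

\begin{proof}
Put $E'=E(i)$. Given $\omega\in\Omega\in\cF$, let $H$ be the stabiliser of
$\Omega$ in $\Gal(E'/\Q(i))$. Theorem~\ref{thm:period}, applied to $H$ and the
restriction of $\omega$ to $\bT$, gives
$\rd(E'^{H_\omega})/\rd(E'^H)\lesssim f$. Every prime occurs in this quotient
with a non-negative exponent.

For our primes $q$, the inertia group $\mathcal I$ in $E'$ fixes $i$ and maps
isomorphically onto $\langle\sigma_q\rangle$. For a subgroup
$J\subset\Gal(E'/\Q)$, the exponent of $q$ in the discriminant of $E'^J$ is the
number of cosets of $J$ minus the number of $\mathcal I$-orbits on them. By
Burnside's formula, the exponent of $q$ in our quotient is therefore the
probability that $\gamma^{-1}\tau\gamma\in H\smallsetminus H_\omega$, for
uniformly random $\tau\in\mathcal I$ and $\gamma\in\Gal(E'/\Q)$. This condition
says that $\tau$ preserves $\gamma\Omega$ and that
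$\tau\gamma\omega-\gamma\omega$ is non-trivial on $\bT$. It remains to take the
geometric mean over $(\Omega,\omega)$, whose distribution is $\cG$-invariant.
\end{proof}

\subsection{The cost of each type}

From now on $\bG$ is $\Q$-simple. Then $R$ has $d$ irreducible components
$R_v$, permuted transitively by $\cG$, and $W=W_0^d$. A subscript $v$ denotes
the component in $R_v$. For $\lambda\in\cG\mu$, each $\lambda_v$ is zero or a
minuscule coweight; in the second case we say that this coweight
\emph{occurs}. The possible types are $\sA_{r-1}$ and $\sB_r$ with $r\ge2$,
$\sC_r$ with $r\ge3$, $\sD_r$ with $r\ge4$, $\sE_6$ and $\sE_7$.

In the usual coordinates, the minuscule coweights are the vectors $\pm e_i$ in
type $\sB_r$, the vectors $\frac12\sum\pm e_i$ in type $\sC_r$, and both kinds
in type $\sD_r$. For $r\ge5$ we say that the type is $\sD_r^\R$ if only the
first kind occurs, $\sD_r^{\mathbb H}$ if only the second kind occurs, and
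\emph{mixed} otherwise.

In type $\sD_4$ the minuscule coweights form three $W_0$-orbits, which we call
\emph{frames}. Each frame consists of four orthogonal \emph{axes} $\pm u$ and
can serve as the set of coordinate vectors. The type is \emph{mixed} if
coweights from all three frames of $R_v$ occur, and $\sD_4^{\mathbb H}$
otherwise. None of these conditions depends on $v$.

\begin{Lem}\label{lem:parity}
Let $R'\subset R$ be a non-empty $\cG$-stable root subsystem.
\begin{enumerate}
\item The set of elements of even order in $\cG^0\cap W(R')$ costs $\#R'$.
\item Suppose that the type is $\sD_r$, and that $R'=\sD_k^d$ consists of the
roots supported on $k\ge2$ chosen coordinates in each component. Then the set
of elements of odd order in $\cG^0\cap W(R')$ costs $2^{k-1}d$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Use the sets $\{\pm\alpha/2\}$ for $\alpha\in R'$. By \eqref{eq:nontriv},
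$\delta(\tau)$ is the proportion of $\alpha\in R'$ with $\tau\alpha=-\alpha$.
Let $\sigma$ have even order $e$. An involution in a Weyl group is a product of
reflections in orthogonal roots, so $\sigma^{e/2}$ negates some root. The orbit
of this root under $\sigma$ provides $e$ pairs
$(\tau,\alpha)\in\langle\sigma\rangle\times R'$ with $\tau\alpha=-\alpha$. Hence
$\bar\delta(\sigma)\ge1/\#R'$.

(2) In each component use the $2^k$ sets $\{\eta_1e_1,\dots,\eta_ke_k\}$ with
$\eta_i=\pm1$. If $k=r=4$, do this for all three frames. Let $\tau\ne1$ have
odd order. Some $\tau_v$ moves $s>0$ coordinates, and the product of the signs
along each of its cycles is $1$. So $\tau$ preserves at least $2^{k-s+1}$ of
the $2^k$ sets and moves $s$ elements of each. By \eqref{eq:nontriv},
$\delta(\tau)\ge2^{1-s}s/(kd)\ge2^{1-k}/d$.
\end{proof}

\begin{Lem}\label{lem:table}
The group $\cG^0$ costs $d\kappa_0$, where $\kappa_0$ is given by
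\[
\begin{array}{c|c|c|c|c|c}
\text{type}&\sA_{r-1},\ \sD_r^{\mathbb H}&\sB_r,\ \sD_r^\R&\sC_r&
\text{mixed }\sD_r&\sE_6,\ \sE_7\\ \hline
\kappa_0&r/2&2&r&2r(r-1)+2^{r-1}&348
\end{array}
\]
\end{Lem}

\begin{proof}
For the first three entries, let $\cF$ consist of the following thin
$W$-orbits, for all $v$:
\begin{itemize}
\item the weights of the standard representation, and those of its dual, in
type $\sA_{r-1}$;
\item the spin weights in type $\sB_r$, and each set of half-spin weights in
type $\sD_r^\R$;
\item the set $\{\pm e_1,\dots,\pm e_r\}$ in types $\sC_r$ and
$\sD_r^{\mathbb H}$, where for $\sD_4^{\mathbb H}$ we take every frame from
which no coweight occurs.
\end{itemize}
Let $1\ne\tau\in\cG^0$. There are $\lambda\in\cG\mu$ and $v$ such that
$y=\tau^{-1}\lambda_v-\lambda_v\ne0$. For a weight $\omega$ of $R_v$, the
character $\tau\omega-\omega$ is non-trivial on $\bT$ whenever
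$\langle\omega,y\rangle\ne0$. The vector $y$ has at least two non-zero
coordinates in types $\sA$ and $\sD^{\mathbb H}$, and at least one in type
$\sC$. In types $\sB$ and $\sD^\R$ it is $\pm e_i\pm e_j$ or $\pm2e_i$. In
each case $\langle\omega,y\rangle\neq0$ for a proportion at least $1/\kappa_0$
of each of our orbits in the component $v$. So $\delta(\tau)\ge1/(d\kappa_0)$.

The fourth entry is Lemma~\ref{lem:parity} with $R'=R$.

Consider $\sE_7$; the data for $\sE_6$ are in brackets. The elements of even
order cost $126d$ [$72d$]. By Carter's tables \cite{Ca}, an element of $W_0$ of
odd order either lies in the Weyl group of a subsystem $\sA_7$ [$\sA_5$], or
belongs to one of the classes $3\sA_2$ and $\sE_6(a_1)$. These have orders $3$
and $9$, and the cube of the second is the first. Each subsystem of type $\sA$
provides two thin sets, namely the weights of its standard representation and
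their negatives.

There are $36$ subsystems $\sA_7$ [$\sA_5$] in each component, and a
non-trivial permutation of odd order moves at least three points. So the
elements of odd order all of whose components are of the first sort cost
$36\cdot\frac83d=96d$ [$72d$].

There are $336$ [$120$] subsystems $\sA_2$ in each component. An element $\tau$
of class $3\sA_2$ satisfies $1+\tau+\tau^2=0$ on the $72$ roots of a subsystem
$\sE_6$, so it acts as a rotation of order $3$ on $12$ subsystems $\sA_2$. If
some $\sigma_v$ is of the second sort, then at least $2/9$ of the powers of
$\sigma$ have $v$-component of class $3\sA_2$. The remaining elements therefore
cost $\frac92\cdot\frac{336}{12}d=126d$ [$45d$]. The total is $348d$ [$189d$].
\end{proof}

\begin{Rem}\label{rem:explicit}
For arbitrary $\bG$, let $\kappa$ be the sum of the numbers $\kappa_0$ over all
irreducible components of $R$. Lemma~\ref{lem:table} and
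Proposition~\ref{prop:level} already give
$[F(p):F]\gg I(p)^{1-\e}\rd(L)^{1/\kappa-\e}$. This proves \eqref{eq:LGO}, and
it is stronger than Theorem~\ref{thm:main} when $[L:\Q]<w/\kappa$.
\end{Rem}

\subsection{The index}

Let $H_v$ be the projection of $\cG^0$ to the $v$-th factor of $W_0^d$, and let
$N_v$ be the intersection of $\cG^0$ with that factor. Then $N_v$ is normal in
$H_v$. The indices
\[
  a=[W_0:H_v],\qquad b=[W_0:N_v]
\]
do not depend on $v$, and $a\le b$. Call $\cG^0$ \emph{full} if it surjects
onto every product of one or two factors.

\begin{Lem}\label{lem:index}
\begin{enumerate}
\item If $\cG^0$ is full, then $N_v$ contains the last term of the lower
central series of $W_0$.
\item If $\cG^0$ is not full and $d\ge2$, then $m\ge dab/2$.
\item Suppose that $\cG^0$ is not full, that $b\ge n$, and that $b\ge2n$ in case
$N_v$ is normal in $W_0$. Then $m\ge dn$.
\end{enumerate}
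\end{Lem}

\begin{proof}
(1) This is clear if $d=1$. Otherwise, for each $v'\ne v$ choose an element of
$\cG^0$ with trivial component at $v'$ and with any prescribed component at
$v$. The iterated commutator of these elements lies in $N_v$.

(2) Order the factors, and let $H^{(j)}$ be the projection to the $j$-th factor
of the subgroup of $\cG^0$ which is trivial on the earlier ones. Then
$m=\prod_j[W_0:H^{(j)}]$. All terms are at least $a$, and the last is $b$. If
$a\ge2$, we get $m\ge a^{d-1}b\ge dab/2$.

If $a=1$, join two factors by an edge when $\cG^0$ does not surject onto their
product. This graph has an edge and is $\cG$-invariant, so it has no isolated
vertex. We can thus order the factors so that at least $\lceil d/2\rceil$ of
them, including the last, are joined to an earlier one. For these we have
$H^{(j)}\ne W_0$. Hence $m\ge2^{\lceil d/2\rceil-1}b\ge db/2$.

(3) If $d=1$, then $m=b$. Otherwise use (2), noting that $N_v$ is normal in
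$W_0$ when $a=1$.
\end{proof}

\subsection{End of the proof}

Assume that $m\ge2$. We must show that $\cG^0$ costs $m-1$. This holds if $M$
is unipotent, by Lemma~\ref{lem:alg}. It also holds if $m\ge d\kappa_0+1$, by
Lemma~\ref{lem:table}.

\smallskip\noindent\emph{Types $\sA_1$ and $\sB_2$.}
Here $W$ is a $2$-group, so $M$ is unipotent if it is a $2$-group. Suppose that
$\cG^0$ is full, and let $\ell$ be an odd prime. Then $P^\vee/\ell P^\vee$ is a
sum of $d$ pairwise non-isomorphic simple $\cG^0$-modules, and $\Lambda$ has
non-zero image in each. So $\Lambda+\ell P^\vee=P^\vee$, and $M$ is a
$2$-group. Now suppose that $\cG^0$ is not full.

In type $\sA_1$ there is nothing to prove if $\cG^0=1$. Otherwise the $d$
coordinate characters of $\cG^0$ are non-trivial, and each is repeated the same
number $t\ge2$ of times. Then $m\ge2^{d-d/t}\ge d/t+1$. Each $\tau\neq1$ negates
at least $t$ of the $d$ pairs of roots, so the sets $\{\pm\alpha/2\}$ show that
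$\cG^0$ costs $d/t$.

In type $\sB_2$, if $-1\in N_v$, then $\Lambda$ contains twice each coweight
that occurs. These coweights are, up to sign, part of a basis of $P^\vee$, so
$2M=0$. If $-1\notin N_v$, then $b\ge4$, and $b=8$ if $N_v$ is normal. So
$m\ge4d>d\kappa_0$.

\smallskip
In all other types the lower central series of $W_0$ stops at the derived group
$W_0'$. In types $\sB$, $\sC$ and $\sD$ we have $W_0'=U\rtimes\fA_r$, where $U$
is the group of even sign changes and $\fA_r$ is the alternating group.

\smallskip\noindent\emph{Type $\sC_r$.}
If $N_v\supset U$, then $\Lambda$ contains the lattice spanned by the vectors
$e_i\pm e_j$ in each component. This lattice has index $2$ in $\Z^r$, which has
index $2$ in the coweight lattice. So $M$ is unipotent.

Otherwise $\cG^0$ is not full, and $U$ acts non-trivially on an irreducible
constituent of $\C[W_0/N_v]$. A character of $\{\pm1\}^r$ which is non-trivial
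on $U$ has at least $r$ conjugates, so this constituent has dimension at least
$r$. Hence $b\ge r+1$, and $b\ge r^2\ge2(r+1)$ if $N_v$ is normal. So
$m\ge d(r+1)>d\kappa_0$.

\smallskip
In the remaining types $W_0'$ is transitive on each $W_0$-orbit of minuscule
coweights. If $N_v\supset W_0'$, it follows as in the case $m=1$ that
$\Lambda\supset Q^\vee$, so $M$ is unipotent. \emph{We therefore assume that
$N_v\not\supset W_0'$.} In particular $\cG^0$ is not full.

\smallskip\noindent\emph{Types $\sA_{r-1}$ and $\sB_r$ with $r\ge3$, and types
$\sD_r^\R$ and $\sD_r^{\mathbb H}$.}
Let $n$ be the least index of a subgroup of $W_0$ not containing $W_0'$. Clearly
$n\ge3$. For $r\ge5$ we have $n\ge r$, since $\fA_r$ acts trivially on any set of
fewer than $r$ points and has normal closure $W_0'$. Thus $n\ge\kappa_0+1$ in all
cases. We have $b\ge n$. If $N_v$ is normal, then $W_0/N_v$ is not nilpotent, so
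it has a non-normal subgroup, and $b\ge2n$. Hence $m\ge dn\ge d\kappa_0+1$.

\smallskip\noindent\emph{Mixed type $\sD_r$ with $r\ge5$.}
Here $d\ge2$, since automorphisms of $\sD_r$ preserve the two kinds of
coweights. So $m\ge dab/2$. Consider the partition of the $r$ coordinates of
$R_v$ into $N_v$-orbits. It is preserved by $H_v$.

Suppose first that all orbits have size at most $r/2$. We show that
$ab>2\kappa_0=4r(r-1)+2^r$. If all orbits are points, then $b\ge r!>2\kappa_0$.
Otherwise the image of $H_v$ in the symmetric group $\fS_r$ does not contain
$\fA_r$, so $a\ge r$. For $r=6$ we even have $a\ge10$, since there are at least
$10$ partitions of each possible shape. Moreover
$b\ge r!/(\lfloor r/2\rfloor!)^2$. For $r=5,6,7$ this gives $ab\ge150,200,980$,
while $2\kappa_0=112,184,296$. For $r\ge8$ we have
$ab\ge r\binom r{\lfloor r/2\rfloor}>2^{r+1}>2\kappa_0$.

Suppose now that there is an orbit $B_v$ of size $r-k>r/2$. The union $B$ of the
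$B_v$ is a single $\cG$-orbit of coordinates. So either for every $i\in B$ one of
$\pm e_i$ occurs, or this is true for no $i\in B$. Let $\cA$ be the set of
elements of $\cG^0$ which move some $e_i$ with $i\in B$.

In the first case, $\Lambda$ contains the lattice $\Lambda_{1,v}$ spanned by the
vectors $\tau e_i-e_i$ with $\tau\in N_v$ and $i\in B_v$. The quotient
$\Z^{B_v}/\Lambda_{1,v}$ is $\Z$ or $\Z/2\Z$, and $\Z^r$ has index $2$ in the
coweight lattice. So $\Lambda_1=\bigoplus_v\Lambda_{1,v}$ satisfies the
hypothesis of Lemma~\ref{lem:alg}. For distinct $i,j\in B_v$ it contains one of
$e_i\pm e_j$. As $\#B_v\ge3$, every element of $\cA$ acts non-trivially on
$\Lambda_1$. Hence $\cA$ costs $2$. If $k=0$, then $\cG^0$ costs $1$ and we are
done.

In the second case $k\ge1$, and the sets $\{\pm e_i:i\in B_v\}$ are thin. If
$\tau e_i\ne e_i$, then $\tau e_i-e_i$ is a root or equals $-2e_i$. It is
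non-trivial on $\bT$, by \eqref{eq:nontriv} or because a coweight
$\frac12\sum\pm e_j$ occurs. So $\delta\ge1/(rd)$ on $\cA$. At least half of the
powers of an element of $\cA$ lie in $\cA$, so $\cA$ costs $2rd$.

In both cases the complement of $\cA$ lies in $W(\sD_k)^d$, which is trivial if
$k=1$. By Lemma~\ref{lem:parity}, $\cG^0$ costs $d(2r+2k(k-1)+2^{k-1})$. Since
$b\ge a\ge\binom rk$, it suffices to check that
\[
  \binom rk^2>4r+4k(k-1)+2^k\qquad(1\le k<r/2).
\]
For $k=1$ this holds because $r\ge5$. For $k\ge2$ the right side is at most
$5\binom rk$, and $\binom rk\ge10$.

\smallskip\noindent\emph{Mixed type $\sD_4$ and types $\sE_6$, $\sE_7$, with
$d=1$.}
We identify roots with coroots, so that $P^\vee$ is the dual lattice of $Q$.
Embed $Q$ in the lattice $\sE_8$ with orthogonal complement $Q'$ of type $\sD_4$,
$\sA_2$, $\sA_1$ respectively. Orthogonal projection identifies $\sE_8/Q'$ with
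$P^\vee$, and $W$ acts on $\sE_8$ fixing $Q'$.

A minuscule coweight has square length $1$, $4/3$, $3/2$ respectively. Each
non-zero class of the dual of $Q'$ modulo $Q'$ contains a vector of square length
$1$, $2/3$, $1/2$ respectively. So each element of $\cG\mu$ lifts to a root of
$\sE_8$ which is not orthogonal to $Q'$. Therefore the preimage
$\widetilde\Lambda\subset\sE_8$ of $\Lambda$ is an irreducible root lattice. The
group $M$ is the torsion subgroup of $\sE_8/\widetilde\Lambda$, so $(\#M)^2$
divides $\det\widetilde\Lambda\le9$. If $\#M\le2$, then $M$ is unipotent.

Otherwise $\#M=3$ and $\widetilde\Lambda=\sA_8$. Then $\cG$ acts on $M$ by an odd
quadratic character $\chi$, and $M$ is a quotient of the lattice $\Z(\chi)$.
Lemma~\ref{lem:coinv}, \eqref{eq:BS} and Proposition~\ref{prop:class}(1) give
$f^2\gtrsim\ff(Y)/\ff(\Z(\chi))$. If $\chi(\sigma_q)=1$, the exponent of $q$ in
this quotient is at least $2(1-1/e_q)$, as in Lemma~\ref{lem:alg}. If
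$\chi(\sigma_q)=-1$, then $\sigma_q$ acts on $\sA_8$ as minus a permutation of
nine letters. Its fixed space then has dimension at most $4$, so the exponent of
$q$ is at least $4-1=3$. Thus $\cG^0$ costs $1$.

\smallskip\noindent\emph{Types $\sE_6$ and $\sE_7$, with $d\ge2$.}
The group $W_0'$ is simple of order at least $25920$, and its proper subgroups
have index at least $27$ \cite{Atlas}. If $H_v\not\supset W_0'$, then
$b\ge a\ge27$. Otherwise $N_v\cap W_0'=1$ and $b\ge25920$. In both cases
$ab\ge729>2\kappa_0$, so $m>d\kappa_0$.

\smallskip\noindent\emph{Mixed type $\sD_4$, with $d\ge2$.}
Here $\kappa_0=32$, so we are done if $ab>64$. The set $R'_v=R_v\cap\Lambda$ is an
$H_v$-stable root subsystem, whose type does not depend on $v$. We go through the
possibilities.
\begin{itemize}
\item If $R'_v=\sD_4$, then $\Lambda\supset Q^\vee$. If $R'_v=4\sA_1$, then its
stabiliser has order $64$, and both $\cG^0$ and $M$ are $2$-groups. In both cases
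$M$ is unipotent.
\item If $R'_v=\sA_3$, then in a suitable frame it consists of the roots
supported on three coordinates. Its span has index $2$ in its saturation $\Z^3$,
on which $H_v$ acts faithfully. So $\cG^0$ costs $1$ by Lemma~\ref{lem:alg}.
\item If $R'_v$ is $\sA_1$, $3\sA_1$ or $\sA_2$, it has $12$, $12$ or $16$
conjugates. So $b\ge a\ge12$.
\end{itemize}
For the last two possibilities, note that if $u$ occurs and $\tau\in N_v$, then
either $\tau u=\pm u$ or $\tau u-u\in R'_v$.
\begin{itemize}
\item If $R'_v=2\sA_1$, choose the frame so that $R'_v=\{\pm e_1\pm e_2\}$. Its
stabiliser has index $6$ and contains $U$, which is transitive on the four axes
of either of the other frames. Let $u$ occur in one of those frames. Exactly one
root of $R'_v$ pairs with $u$ to $-1$, so the $N_v$-orbit of the axis $\pm u$ has
at most two elements. Hence $a\ge6$ and $b\ge12$.
\item If $R'_v$ is empty, then $N_v$ fixes every axis containing a coweight that
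occurs. The set of these axes is $H_v$-stable and meets each frame. If it has
just one axis in each frame, then $b\ge a\ge16$. Otherwise $N_v$ fixes two axes
of one frame and one axis of another, so $b\ge48$. This suffices if $a\ge2$. If
$a=1$, then $N_v$ fixes all twelve axes, so $N_v\subset\{\pm1\}$ and $b\ge96$.
\end{itemize}
This completes the proof of Proposition~\ref{prop:roots}, and hence of
Theorem~\ref{thm:main}. \qed

\section{Special points of small degree: proof of Theorem~\ref{thm:sharp}}

Let $F_0$ be as in the introduction. We construct maximal tori whose Galois group
is as large as possible and whose inertia groups are generated by reflections. We
then embed them in $\bG$ so that $I(p)$ is small. For the facts on algebraic
groups and Galois cohomology used below, see \cite{PR}.

We may assume that $K=\prod_qK_q$. Choose a multiple $N$ of $6w\,d_{F_0}$ such
that $\bG$ extends to a semisimple group over $\Z[1/N]$, with $K_q=\bG(\Z_q)$ for
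$q\nmid N$.

\subsection{The tori}

Let $\mathcal Z\subset\fg$ be the closed subscheme on which $0$ is an eigenvalue
of $\ad\xi$ of multiplicity greater than $\operatorname{rank}\bG+2$. It consists
of the elements whose semisimple part is killed by two non-proportional roots, so
it has codimension at least $2$. The characteristic polynomial of $\ad\xi$ has
Galois group $W$ over the function field $\overline\Q(\fg)$. By Bertini's theorem
the same holds on a general line in $\fg$, and a general line misses $\mathcal Z$.

The elements of $\fg_\R$ whose centraliser is a compact maximal torus form a
non-empty open cone. We may therefore choose a general line $\xi_t=\xi+t\xi'$ with
$\xi,\xi'$ integral and $\xi'$ in this cone. By the Nullstellensatz, after
enlarging $N$ the line misses $\mathcal Z$ modulo every prime $q\nmid N$.

For every large integer $t$, the centraliser $\bT_t$ of $\xi_t$ is a maximal torus
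which is compact over $\R$. Its splitting field $L_t$ contains $F_0$. Fix one such
integer $t_0$, and a prime $q_0$ whose Frobenius in $L_{t_0}$ is complex
conjugation. We restrict $t$ to the class of $t_0$ modulo a high power of $q_0$.
Then $\bT_t$ is conjugate to $\bT_{t_0}$ over $\Q_{q_0}$, so the local Galois group
at $q_0$ acts on $X_*(\bT_t)$ with image $\{\pm1\}$. We enlarge $N$ so that
$q_0\mid N$.

By Hilbert's irreducibility theorem, for every number field $k\supset F_0$ there
are arbitrarily large $t$ in our progression with $[L_tk:k]=\#W$. We obtain a
sequence of tori $\bT=\bT_t$ with pairwise distinct splitting fields $L$ and with
$\Gal(L/F_0)=W$. In particular $[L:\Q]=w$ and $d_L\to\infty$.

\begin{Lem}\label{lem:local}
Let $q\nmid N$. The inertia group at $q$ in $L$ is trivial or generated by a
reflection; let $e_q\le2$ be its order. There is an embedding
$j_q\colon\bT\to\bG$ over $\Q_q$, conjugate to the inclusion over
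$\overline\Q_q$, such that $j_q^{-1}(K_q)$ has index at most $e_q$ in
$K^m_{\bT,q}$.
\end{Lem}

\begin{proof}
Let $\bar\xi$ be the reduction of $\xi_t$ modulo $q$. Since
$\bar\xi\notin\mathcal Z$, the connected centraliser of its semisimple part is a
reductive group of semisimple rank at most $1$. It is the centraliser of a torus.
By lifting this torus, we lift it to a reductive subgroup $\bH\subset\bG$ over
$\Z_q$. The adjoint action $\bG\times\Lie\bH\to\fg$ is smooth at $(1,\bar\xi)$,
because $\ad\bar\xi$ is invertible on $\fg/\Lie\bH$. By Hensel's lemma, after
conjugating $\bH$ by $\bG(\Z_q)$ we have $\xi_t\in\Lie\bH$. Hence
$\bT\subset\bH$ over $\Q_q$.

If $\bH$ is a torus, then $e_q=1$ and we take the inclusion for $j_q$. Otherwise
$\bH^{\rm ad}\simeq\PGL_2$ over $\Z_q$, and the image of $\bT$ in $\PGL_2$ is the
torus of a quadratic \'etale algebra $k_q$. The connected centre of $\bH$ is
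unramified. So inertia acts trivially if $k_q$ is unramified, and through a
reflection otherwise.

Let $j_q$ be given by an element of $\PGL_2(\Q_q)$, acting on $\bH_{\Q_q}$, which
conjugates the maximal order of $k_q$ into $M_2(\Z_q)$. A subgroup of index at
most $e_q$ in $j_q(K^m_{\bT,q})$ then maps into $\PGL_2(\Z_q)$. Being compact, it
also maps into $\bH^{\rm ab}(\Z_q)$. Since
$\bH\to\bH^{\rm ad}\times\bH^{\rm ab}$ is finite, this subgroup lies in
$\bH(\Z_q)\subset K_q$.
\end{proof}

\subsection{The points}

Let $\bT^{\rm sc}$ be the preimage of $\bT$ in the simply connected cover
$\bG^{\rm sc}$. Writing $j_q$ as conjugation by
$g_q\in\bG^{\rm sc}(\overline\Q_q)$, we get a cocycle
$\sigma\mapsto g_q^{-1}\sigma(g_q)$ and a class
$c_q\in H^1(\Q_q,\bT^{\rm sc})$. For almost all $q$ we may take $g_q=1$.
Tate-Nakayama duality gives an exact sequence
\[
  H^1(\Q,\bT^{\rm sc})\to\bigoplus_{q\le\infty}H^1(\Q_q,\bT^{\rm sc})
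  \to(Q^\vee)_{\Gal(L/\Q)}.
\]
The summand at $q_0$ is $Q^\vee/2Q^\vee$, and it surjects onto the last group.
Hence there is a global class which equals $c_q$ at every $q\nmid N$ and is
trivial at infinity. By the Hasse principle for simply connected groups, its image
in $H^1(\Q,\bG^{\rm sc})$ is trivial. It therefore comes from an embedding
$j\colon\bT\to\bG$ over $\Q$ which is $\bG(\Q_q)$-conjugate to $j_q$ for every
$q\nmid N$.

For each $q\mid N$ there are only finitely many conjugacy classes of maximal tori
in $\bG_{\Q_q}$. Together with Lemma~\ref{lem:local}, this gives $g\in\bG(\A_f)$
with
\[
  [K^m_\bT:j^{-1}(gKg^{-1})]\ll\prod_{q\nmid N}e_q\lesssim1.
\]
The set $\bG(\Q)^+\backslash\bG(\A_f)/K$ is finite. After conjugating $j$ by
$\bG(\Q)^+$, we may thus assume that $g$ lies in a fixed finite set. Then
$[K^m_\bT:j^{-1}(K)]\lesssim1$.

The compact maximal tori of $\bG(\R)^+$ are conjugate, so some $x\in X$ factors
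through $j(\bT)_\R$. As the Galois group contains $W$, the conjugates of its Hodge
cocharacter span $X_*(j(\bT))\otimes\Q$. So $p=\pi(x)$ is a special point with
Mumford-Tate group $j(\bT)$, splitting field $L$ and $I(p)\lesssim1$.

Let $D$ be the product of the primes $q\nmid N$ which ramify in $L$. The primes
dividing $N$ contribute bounded factors to discriminants and conductors. By
Lemma~\ref{lem:local} we therefore have $d_L\asymp D^{w/2}$ and
$\ff(X_*(\bT))\asymp D$. Proposition~\ref{prop:level} and \eqref{eq:BS} give
\[
  [F(p):F]\ll I(p)\,\#\Cl(\bT)\lesssim D^{1/2}\asymp d_L^{1/w}.
\]
The matching lower bound is Theorem~\ref{thm:main}. This proves
Theorem~\ref{thm:sharp}. \qed

\end{document}
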